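\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}

\title{On testing hypergraphs for positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a uniform hypergraph with no stable involution has negative
density in a step function of explicitly bounded size. The bound is doubly
exponential when the automorphism group has odd order, and of tower type in
general. It gives an effective form of Sidorenko's theorem on Levi graphs, for
every uniformity. We also show that exponential size can be necessary.
Finally, we prove that positivity can be decided in polynomial time when the
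maximum degree is at most $5$, and is NP-complete when it is at most $6$.
\end{abstract}

\section{Introduction}

Let $r\ge2$. By an \emph{$r$-graph} we mean a nonempty $r$-uniform hypergraph
without multiple edges or isolated vertices. A \emph{kernel} is a bounded
measurable symmetric function $f:[0,1]^r\to\mathbb R$. The density of an
$r$-graph $H$ in $f$ is
\[
 t_H(f):=\int_{[0,1]^{V(H)}}\prod_{e\in E(H)}f(x_e)\,dx,
 \qquad x_e=(x_v)_{v\in e}.
\]
We call $f$ a \emph{witness} for $H$ if $t_H(f)<0$, and we call $H$
\emph{positive} if it has no witness. A kernel is a \emph{step function of size
$q$} if it is constant on the cells obtained by cutting $[0,1]$ into $q$ equal
intervals.

Consider an automorphism $\pi$ of $H$ with $\pi^2=\mathrm{id}$, together with a
partition $V(H)=V_0\cup V_+\cup V_-$ in which $V_0$ is the set of fixed vertices
and $\pi(V_+)=V_-$. It is a \emph{stable involution} if each edge meets exactly
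one of $V_+$ and $V_-$. In that case no edge is mapped to itself, and
integrating over the variables in $V_+\cup V_-$ leaves a square, so $H$ is
positive. The converse was conjectured for graphs by Antol\'in Camarena,
Cs\'oka, Hubai, Lippner and Lov\'asz \cite{ACHLL}, and for $r$-graphs by
Sidorenko \cite{Sid}.

The \emph{Levi graph} $L(H)$ is the vertex--edge incidence graph of $H$.
Sidorenko \cite{Sid} proved that, for odd $r$, a connected $r$-graph is positive
exactly when its Levi graph is. Conlon, Lee and Versteegen \cite{CLV} showed
that a connected positive graph has a vertex of even degree. Garbe and Wei
\cite{GW} established an analogue of the conjecture for matrix words, where
positivity can be decided in quadratic time.

Our subject is the size of witnesses and the complexity of deciding whether one
exists. For general polynomial inequalities between densities, validity is
undecidable \cite{BRW}, so the size of a counterexample has no computable bound.
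For a single density we obtain an explicit bound.

Put $\exp_0(x)=x$ and $\exp_{j+1}(x)=2^{\exp_j(x)}$. For a finite group
$\Gamma$, let $\ell(\Gamma)$ be the largest number of terms in a strictly
decreasing chain of subgroups of even order. Thus
$\ell(\Gamma)\le\log_2|\Gamma|$, and $\ell(\Gamma)=0$ if $|\Gamma|$ is odd.

\begin{theorem}\label{th:upper}
There is an absolute constant $K$ with the following property. For an $r$-graph
$H$ with $m$ edges, let
\[
 Q(H):=\exp_{\ell(\Aut H)+2}\bigl(K(rm)^5\bigr).
\]
If $H$ has no stable involution, then some step function $f$ of size at most
$Q(H)$ satisfies $|f|\le1$ and $t_H(f)\le-1/Q(H)$.
\end{theorem}

The qualitative part of this statement is the conjecture of \cite{ACHLL,Sid}.
To apply it to Levi graphs, call an involution \emph{weakly stable} if each edge
either meets exactly one of $V_+,V_-$, or is mapped to itself and avoids $V_0$.
The second alternative cannot occur for odd $r$.

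\begin{corollary}\label{cor:levi}
For a connected $r$-graph $H$, the following are equivalent:
\begin{enumerate}
\item[(a)] $L(H)$ is positive;
\item[(b)] $t_{L(H)}(f)\ge0$ for all step functions $f$ of size at most $Q(L(H))$;
\item[(c)] $H$ has a weakly stable involution.
\end{enumerate}
For odd $r$, they are also equivalent to the positivity of $H$.
\end{corollary}

The bound in Theorem~\ref{th:upper} cannot be made subexponential, either for
the size of $f$ or for the value of $t_H(f)$.

\begin{theorem}\label{th:lower}
For every $r\ge2$ and every odd $k$, there is a non-positive connected $r$-graph
$H$ with $20k$ edges such that $t_H(f)\ge0$ for all step functions of size at
most $2^{k/4}$, and $t_H(f)\ge-2^{-k}$ for all kernels with $|f|\le1$.
\end{theorem}

Our last result finds the degree at which recognition becomes hard.

\begin{theorem}\label{th:np}
Fix $r\ge2$ and $\Delta$. Deciding whether an $r$-graph of maximum degree at
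most $\Delta$ is positive takes polynomial time if $\Delta\le5$, and is
NP-complete if $\Delta\ge6$. For $r=2$, the hardness holds already for connected
bipartite graphs.
\end{theorem}

Several ingredients of the proof of Theorem~\ref{th:upper} have precedents.
Refining a partition and amplifying selected terms is the method of
\cite{ACHLL}. Lemma~\ref{lem:sum} extends the sum-and-product argument in
\cite[Theorem~1.1]{Sid}. Lemma~\ref{lem:merge} adapts three tools from the theory
of graph norms: tensor powers \cite{Hat}, first-order perturbation \cite{Sid20},
and the Hessian test for convexity \cite{LS}.

\section{Proofs}

Fix an $r$-graph $H=(V,E)$ with $n$ vertices and $m$ edges, and put $M=rm$, so
that $n,m\le M$. Logarithms are binary and implied constants are absolute. We
shall use the following elementary fact.
\begin{equation}\label{eq:lead}
\parbox{0.85\textwidth}{If the coefficients of a nonzero integer polynomial are
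at most $\lambda-1$ in absolute value, then its value at $\lambda$ has the sign
of its leading coefficient.}
\end{equation}

A \emph{model} is a family $F=(F_e)_{e\in E}$ of symmetric $r$-dimensional
integer tensors of a common size $q$. Put
\[
 Z(F):=\sum_{x:V\to[q]}\ \prod_{e\in E}F_e(x_e).
\]
The \emph{cost} of $F$ is $q\max(1,h)$, where $h$ is the largest absolute value
of an entry. A model of cost $b$ has $|Z(F)|\le b^M$. Under the edgewise
Kronecker product $\otimes$, the function $Z$ is multiplicative and the cost is
submultiplicative. The empty product has size $1$ and all entries equal to $1$.

Let $\mathcal P$ be a partition of $E$. A \emph{$\mathcal P$-model} uses a single
tensor $F_C$ on each class $C$. Let $w(\mathcal P)$ be the least cost of a
$\mathcal P$-model with $Z<0$, or $\infty$ if there is none. Let
$\Aut\mathcal P$ be the group of automorphisms of $H$ that preserve every class.
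We shall bound $w(\mathcal P)$ by induction, from fine partitions to coarse ones.

In the next three lemmas, $\mathcal P$ and a class $C$ of size $c$ are fixed. A
\emph{marked model} $X=(F,U)$ is a $\mathcal P$-model $F$ with one more symmetric
integer tensor $U$ of the same size. Costs and products of marked models are
defined as above. For $S\subseteq C$, let $Z_S(X)$ be the value of $Z$ when $U$
replaces $F_C$ on the edges of $S$. Each $Z_S$ is multiplicative. For
$\emptyset\ne S\subsetneq C$, let $\mathcal P_S$ be obtained by splitting $C$
into $S$ and $C\setminus S$. Then $w(\mathcal P_S)$ is the least cost of a marked
model with $Z_S<0$.

\begin{lemma}\label{lem:sum}
Let $\mathcal S$ be a family of $k$ nonempty proper subsets of $C$, with
$w(\mathcal P_S)\le s$ for all $S\in\mathcal S$. For any numbers $\alpha_S\ge0$,
there is a marked model $X$ of cost at most $s^k$ such that
\[
 \sum_{S\in\mathcal S}\alpha_SZ_S(X)\le-2^{-k}\sum_{S\in\mathcal S}\alpha_S.
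\]
\end{lemma}

\begin{proof}[\bf Proof]
For $R\in\mathcal S$, choose $X_R$ of cost at most $s$ with
$a_R:=-Z_R(X_R)\ge1$. Let $X$ be a random product that includes each $X_R$
independently with probability $1/(1+a_R)$. For $S\in\mathcal S$,
\[
 \mathbb E\,Z_S(X)=\prod_{R\in\mathcal S}\frac{Z_S(X_R)+a_R}{1+a_R}=0,
\]
because the factor with $R=S$ vanishes. So $\sum\alpha_SZ_S(X)$ has mean zero.
With probability at least $2^{-k}$ the product is empty, and the sum equals
$\sum\alpha_S$. Some outcome therefore satisfies the required inequality.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $c$ be even, let $b,s\ge2$, and suppose that $w(\mathcal P_S)\le s$ whenever
$\emptyset\ne S\subsetneq C$. Suppose that a marked model $(F,U)$ of cost at most
$b$ satisfies one of the following:
\begin{enumerate}
\item[(i)] the numbers $Z_{\{e\}}(F,U)$, $e\in C$, are not all equal;
\item[(ii)] $c\ge4$ and $\sum_{|S|=2}Z_S(F,U)<0$.
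\end{enumerate}
Then $\log w(\mathcal P)\le b^{O(M^3)}\log s$.
\end{lemma}

\begin{proof}[\bf Proof]
Write $z=Z(F)$ and $z_e=Z_{\{e\}}(F,U)$. If $z<0$, then $w(\mathcal P)\le b$, so
assume $z\ge0$. We first find a marked model $Y$ of cost $y\le b^{O(M^2)}$ and a
set $R\subseteq C$ such that
\begin{equation}\label{eq:gap}
 |Z_R(Y)|>\beta:=\max\{|Z_\emptyset(Y)|,\,|Z_C(Y)|\}.
\end{equation}

Suppose that $z=0$. Either hypothesis gives a nonempty $R\subsetneq C$ with
$Z_R(F,U)\ne0$. Multiplying $F_C$ by $\lambda$ multiplies $Z_S$ by
$\lambda^{c-|S|}$. The least integer $\lambda>b^M$ then gives \eqref{eq:gap}.

Suppose that $z>0$. Put
\[
 U'=czU-\Bigl(\sum_{e\in C}z_e\Bigr)F_C,\qquad
 Z'_S=Z_S(F,U'),\qquad \sigma=\sum_{|S|=2}Z'_S.
\]
The numbers $Z'_{\{a\}}=z(cz_a-\sum_ez_e)$, $a\in C$, add up to zero. If (i)
holds, choose $a$ with $Z'_{\{a\}}>0$. If (i) fails, choose any $a\in C$. In that
case $Z'_{\{a\}}=0$, and
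\[
 Z'_S=c^2\bigl(z^2Z_S(F,U)-zz_a^2\bigr)\qquad\text{for }|S|=2,
\]
so (ii) gives $\sigma<0$.

Form $Y$ by replacing $F_C$ with $\lambda^3F_C$ and taking
$(\lambda^3+1)F_C+\lambda^2U'$ as the extra tensor. By multilinearity,
\begin{align*}
 Z_\emptyset(Y)&=z\lambda^{3c},\\
 Z_{\{a\}}(Y)&=z\lambda^{3c}+Z'_{\{a\}}\lambda^{3c-1}+z\lambda^{3c-3},\\
 Z_C(Y)&=\sum_{S\subseteq C}(\lambda^3+1)^{c-|S|}\lambda^{2|S|}Z'_S
 =z\lambda^{3c}+\sigma\lambda^{3c-2}+\text{lower terms}.
\end{align*}
In both cases the four polynomials $Z_\emptyset$, $Z_C$,
$Z_{\{a\}}-Z_\emptyset$ and $Z_{\{a\}}-Z_C$ have positive leading coefficients.
Since $(F,U')$ has cost $b^{O(M)}$, their coefficients are bounded by
$b^{O(M^2)}$. By \eqref{eq:lead}, an integer $\lambda\le b^{O(M^2)}$ gives
\eqref{eq:gap} with $R=\{a\}$.

Now we amplify. Both sides of \eqref{eq:gap} are integers not exceeding $y^M$, so
$|Z_R(Y)|\ge(1+y^{-M})\beta$. Put $k=2^c-2$, and let $N$ be the least even
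integer with $N\ge y^M(k+2+kM\log s)$. Then
\[
 Z_R(Y)^N\ge2^{k+2}s^{kM}\beta^N.
\]
Apply Lemma~\ref{lem:sum} to all nonempty proper subsets of $C$, with
$\alpha_S=Z_S(Y)^N$, to obtain $X$. Write $(G,W)=Y^{\otimes N}\otimes X$.
Replacing $G_C$ by $G_C+W$ gives a $\mathcal P$-model whose value is
\[
 \sum_{S\subseteq C}Z_S(Y)^NZ_S(X)\le2\beta^Ns^{kM}-2^{-k}Z_R(Y)^N<0.
\]
Its cost is at most $2y^Ns^k$. Since $k\le b^M$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:orbit}
If $C$ is not an orbit of $\Aut\mathcal P$, then some marked model of cost at
most $M^2$ satisfies condition \textup{(i)} of Lemma~\ref{lem:merge}.
\end{lemma}

\begin{proof}[\bf Proof]
Choose $a,a'\in C$ in different orbits. Index the tensors by $V$, and regard
their entries as indeterminates, subject only to symmetry. The identity map
contributes the monomial $U(a)\prod_{e\ne a}F_e(e)$ to $Z_{\{a\}}$. A map
$V\to V$ that contributes the same monomial to $Z_{\{a'\}}$ permutes the edges of
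each class and sends $a'$ to $a$. As there are no isolated vertices, such a map
would belong to $\Aut\mathcal P$, contrary to the choice of $a,a'$.

Thus $Z_{\{a\}}-Z_{\{a'\}}$ is a nonzero polynomial of degree $m$. It is nonzero
at some point with coordinates in $\{0,\dots,m\}$, which gives a marked model of
cost at most $nm$.
\end{proof}

\begin{lemma}\label{lem:pairs}
Suppose that $H$ has no stable involution, and that every class of $\mathcal P$
is an orbit of $\Aut\mathcal P$ of size $2$. Then
$\log w(\mathcal P)\le2^{O(M)}$.
\end{lemma}

\begin{proof}[\bf Proof]
Let the classes be $\{e_j,e_j'\}$, $1\le j\le m/2$. On the $j$th class use the
tensor, indexed by $V$, that equals $y_j$ on $e_j$, equals $1$ on $e'_j$, and
vanishes elsewhere. Then $Z$ is a nonzero polynomial of degree at most $2$ in
each $y_j$, with coefficients in $\{0,\dots,n^n\}$. Substitute
$y_j=\pm\lambda^{3^{j-1}}$, where $\lambda=n^n+1$. Distinct monomials become
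distinct powers of $\lambda$. If the monomial with the highest power has degree
$1$ in some $y_j$, then by \eqref{eq:lead} a suitable choice of signs gives
$Z<0$, at the required cost.

It remains to exclude the case that all its exponents are $0$ or $2$. In that
case, after renaming the edges within the classes, some map $\varphi:V\to V$
sends both $e_j$ and $e_j'$ onto $e_j$ for every $j$. It permutes the set
$\bigcup_je_j$. Replacing $\varphi$ by a power, we may assume that it fixes this
set pointwise.

Put $E_+=\{e_j\}_j$ and $E_-=\{e'_j\}_j$, and let $\tau:E\to E$ exchange the two
edges of every class. Denote by $E(v)$ the set of edges containing $v$. If
$v\in e'_j\setminus e_j$, then $\varphi(v)\ne v$, and hence $E(v)\subseteq E_-$.
If $v\in e_j\setminus e'_j$, take $g\in\Aut\mathcal P$ exchanging $e_j$ and
$e'_j$. Then $E(gv)\subseteq E_-$, so $E(v)$ contains no whole class. By the
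previous observation, $E(v)\subseteq E_+$.

Consequently each $E(v)$ is $\tau$-invariant, or lies in $E_+$, or lies in
$E_-$. Let $V_0,V_+,V_-$ be the corresponding sets of vertices. If $v\notin V_0$
and $g\in\Aut\mathcal P$ moves an edge of $E(v)$, this trichotomy applied to $gv$
shows that $gE(v)=\tau E(v)$. So the sets $E(v)$ and $\tau E(v)$ occur as $E(u)$
for equally many vertices $u$. We can therefore choose an involution $\pi$ of
$V$, fixing $V_0$, with $E(\pi v)=\tau E(v)$ for all $v$.

This $\pi$ is an automorphism that maps each edge $e$ to $\tau e\ne e$. Hence no
edge lies in $V_0$, and by construction no edge meets both $V_+$ and $V_-$. Thus
$\pi$ is stable, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th:upper}]
Let $B=2^{K_0M^4}$, where $K_0$ is a large absolute constant. Define
\[
 \Theta_0=B,\qquad \Lambda_j=B^m\Theta_j,\qquad \Theta_{j+1}=2^{B\Lambda_j}.
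\]
We claim that if $\mathcal P$ has $m-d$ classes and $\ell(\Aut\mathcal P)\le j$,
then
\begin{equation}\label{eq:ind}
 \log w(\mathcal P)\le B^d\Theta_j.
\end{equation}
We use induction on $d$, for all $j$ at once. If some class has odd size, give
its edges the constant $-1$ and all other edges the constant $1$. This shows that
$w(\mathcal P)=1$, and covers $d=0$. Assume now that all classes have even size.

Suppose that some class $C$ is not an orbit of $\Aut\mathcal P$. Each
$\Aut\mathcal P_S$ is a subgroup of $\Aut\mathcal P$. By induction and
Lemma~\ref{lem:orbit}, we may apply Lemma~\ref{lem:merge} with
$\log s=B^{d-1}\Theta_j$ and $b=M^2$. Since $M^{O(M^3)}\le B$, we get
\eqref{eq:ind}.

If all classes are orbits of size $2$, then Lemma~\ref{lem:pairs} gives
\eqref{eq:ind}.

Otherwise some class $C$ is an orbit of even size $c\ge4$. Then $\Aut\mathcal P$
has even order, and every $\Aut\mathcal P_S$ is a proper subgroup of it. Hence
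$j\ge1$ and $\ell(\Aut\mathcal P_S)\le j-1$. By induction,
$w(\mathcal P_S)\le s:=2^{\Lambda_{j-1}}$. Lemma~\ref{lem:sum}, applied to the
two-element subsets of $C$ with all $\alpha_S=1$, gives a marked model of cost at
most $s^{M^2}$ satisfying (ii). By Lemma~\ref{lem:merge},
\[
 \log w(\mathcal P)\le s^{O(M^5)}\le2^{B\Lambda_{j-1}}=\Theta_j.
\]
This proves \eqref{eq:ind}.

The numbers $x_j=2B\Lambda_j$ increase from $x_0=2B^{m+2}=2^{O(M^5)}$, and
\[
 x_{j+1}=2B^{m+1}2^{x_j/2}\le x_j2^{x_j/2}\le2^{x_j}.
\]
Apply \eqref{eq:ind} to $\mathcal P=\{E\}$ with $j=\ell:=\ell(\Aut H)$. We obtain
a single integer tensor with $Z\le-1$, whose cost $w$ satisfies
$w^M\le2^{x_\ell}\le\exp_{\ell+1}(x_0)\le Q(H)$. Divide the tensor by the largest
absolute value of its entries. The associated step function $f$ has size at most
$w$, and $t_H(f)\le-w^{-M}$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:levi}]
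A weakly stable involution of $H$ extends to a stable involution of $L(H)$: put
each edge that is not mapped to itself on the side that it meets. So (c) implies
(a), and (a) clearly implies (b).

If (b) holds, then $L(H)$ has a stable involution by Theorem~\ref{th:upper}. As
$L(H)$ is connected, the involution has a fixed vertex and preserves the
bipartition. An edge of $H$ that is fixed as a vertex of $L(H)$ contains no fixed
vertex of $H$. An edge that is moved contains a moved vertex, and all its moved
vertices lie on its own side. This gives (c). The last assertion follows from
Theorem~\ref{th:upper}, because weakly stable involutions are stable when $r$ is
odd.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th:lower}]
Start with five \emph{branch} vertices. For each pair $uv$ of them, take $k$
disjoint sets $S$ of $r-1$ new vertices, and add the edges $S\cup\{u\}$ and
$S\cup\{v\}$. The resulting $r$-graph $H$ has $20k$ edges. Its automorphisms
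permute the branch vertices and permute the sets $S$.

Suppose that $\pi$ is a stable involution. If it fixes two branch vertices $u,v$,
then it permutes the $k$ edges $S\cup\{u\}$ belonging to $uv$. As $k$ is odd, one
of them is mapped to itself, which is impossible. So $\pi$ moves four branch
vertices, and we can choose branch vertices $u\in V_+$ and $v\in V_-$ with
$v\ne\pi u$. A set $S$ belonging to $uv$ must lie in $V_0$. Then
$S\cup\{\pi u\}$ is an edge, which is false. By Theorem~\ref{th:upper}, $H$ is
not positive.

For a kernel $f$, let $A(x,y)=\int_{[0,1]^{r-1}}f(x,s)f(y,s)\,ds$. Points with
$A(x,x)=0$ contribute nothing to $t_H(f)$, and we discard them. Put
$\rho(x,y)=A(x,y)/\sqrt{A(x,x)A(y,y)}$ and $d\nu(x)=A(x,x)^{2k}\,dx$. Then
\[
 t_H(f)=\int\prod_{1\le u<v\le5}\rho(x_u,x_v)^k\,d\nu^5.
\]
The numbers $\rho_{uv}=\rho(x_u,x_v)$ are inner products of unit vectors.

We claim that the integrand is at least $-2^{-k}$. This is clear if some
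$|\rho_{uv}|\le1/2$. Otherwise, the Gram determinant inequality
\[
 1+2\rho_{uv}\rho_{vw}\rho_{uw}-\rho_{uv}^2-\rho_{vw}^2-\rho_{uw}^2\ge0
\]
shows that the product around every triangle is positive. The sign of $\rho_{uv}$
is then $\varepsilon_u\varepsilon_v$ for some $\varepsilon_u=\pm1$. As $K_5$ has
even degrees, the integrand is positive. This proves the claim.

If $|f|\le1$, then $\nu$ has mass at most $1$, and $t_H(f)\ge-2^{-k}$. Now let
$f$ be a step function of size $q$, whose intervals have $\nu$-measures
$\nu_1,\dots,\nu_q$. The integrand equals $1$ when all five points lie in the
same interval. By convexity,
\[
 t_H(f)\ge\sum_i\nu_i^5-2^{-k}\Bigl(\sum_i\nu_i\Bigr)^5
 \ge(q^{-4}-2^{-k})\Bigl(\sum_i\nu_i\Bigr)^5,
\]
which is nonnegative for $q\le2^{k/4}$.
\end{proof}

For Theorem~\ref{th:np} we quote two results. The second is the restricted exact
cover problem, stated in dual form.

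\begin{lemma}[Luks \cite{Luks}]\label{lem:luks}
Isomorphism of vertex-coloured graphs of bounded degree can be decided in
polynomial time.
\end{lemma}

\begin{lemma}[Gonzalez \cite{Gon}]\label{lem:sat}
The following problem is NP-complete. Given a family of three-element sets of
variables, called clauses, with each variable in exactly three clauses, decide
whether some set of variables meets every clause exactly once.
\end{lemma}

\begin{proof}[\bf Proof of Theorem~\ref{th:np}]
By Theorem~\ref{th:upper}, the question is whether there is a stable involution.
In particular, the problem is in NP.

\emph{The case $\Delta\le5$.}
An $r$-graph has a stable involution if and only if, up to isomorphism, each
component without one occurs an even number of times. By Lemma~\ref{lem:luks},
we may assume that $H$ is connected. Write $L=L(H)$.

A \emph{flip} is a pair $D,D'$ of disjoint connected vertex sets in $L$ with two
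properties. First, they have the same set $N$ of outside neighbours, and
$N\subseteq V(H)$. Second, some involutive automorphism $\tau$ of $L$ exchanges
them and fixes all other vertices. The flip \emph{covers} the edges of $H$ that
belong to $D\cup D'$. By Lemma~\ref{lem:luks}, we can test in polynomial time
whether a given pair is a flip.

A stable involution pairs the components of $L-V_0$ into flips that cover every
edge exactly once. Conversely, suppose that some flips cover every edge exactly
once. A vertex of $H$ in one of their sets $D$ has all its edges in $D$. So the
sets of different flips are disjoint and nonadjacent, and the product of the maps
$\tau$ is a stable involution.

Let $A$ be the adjacency matrix of $L$. For distinct edges $e,e'$ of $H$, put
\[
 D(e,e')=\{x\in V(L):\ A^j(e,x)>A^j(e',x)\text{ for some }0\le j<|V(L)|\}.
\]
If a flip has $e\in D$ and $\tau e=e'$, then $D=D(e,e')$ and $D'=D(e',e)$.
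Indeed, applying $\tau$ up to the first visit to $N$ matches the walks from $e$
to $x$ that meet $N$ with the walks from $e'$ to $x$ that meet $N$. The remaining
walks stay in $D$ and $D'$, respectively. Thus each pair of edges determines one
candidate flip, computable in polynomial time.

For every pair of edges whose candidate is a flip, run the following procedure,
starting with that flip. While some edge is uncovered, choose a vertex $v$ that
lies in both a covered and an uncovered edge. Check that exactly two edges at $v$
are uncovered, and that their candidate is a flip covering only uncovered edges.
If so, add this flip; otherwise abandon the run. Accept if some run covers all
edges.

An accepting run gives a stable involution. Conversely, let $\pi$ be one, and
start from a pair $e,\pi e$. As long as all chosen flips come from $\pi$, the
vertex $v$ lies in $V_0$. The covered and the uncovered edges at $v$ then form
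two nonempty sets, each paired off by $\pi$. Since $v$ has degree at most $5$,
exactly two edges are uncovered, and $\pi$ exchanges them. So the next flip also
comes from $\pi$, and the run accepts.

\emph{The case $\Delta\ge6$.}
Take an instance from Lemma~\ref{lem:sat}. First make it connected by linking its
components in a path. To link variables $x$ and $y$, add the clauses
$\{x,a_1,a_2\}$, $\{y,a_3,a_4\}$ and $\{a_1,a_3,a_5\}$, where the $a_i$ are new.
These clauses can be satisfied whatever the values of $x$ and $y$. Every variable
now lies in at most five clauses.

Define a connected bipartite graph $G$ with the following vertices.
\begin{itemize}
\item For each clause $c$, each $x\in c$ and each $i\in\{0,1\}$, there is a
\emph{port} $(c,x,i)$.
\item For each clause $c$ and each $\omega\in\{0,1\}^c$, there is a \emph{clause
vertex}, adjacent to the three ports $(c,x,\omega_x)$.
\item For each variable $x$ and each $i\in\{0,1\}$, there are two \emph{variable
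vertices} with the same five neighbours. These neighbours are all the ports
$(c,x,i)$ and as many new \emph{dummy vertices} as are needed.
\end{itemize}
Ports, clause vertices, variable vertices and dummy vertices have degrees $6$,
$3$, $5$ and $2$, respectively, so automorphisms preserve each kind.

Suppose that a set $T$ meets every clause exactly once. For $x\in T$, exchange
$i=0$ and $i=1$ on the ports, variable vertices and dummy vertices of $x$. For
$x\notin T$, fix its ports and dummy vertices, and exchange the two variable
vertices belonging to each $(x,i)$. In every clause vertex, change the coordinate
that belongs to $T$. This is a stable involution, the side of a moved vertex
being the value of its changed coordinate.

Conversely, let $\pi$ be a stable involution of $G$. It moves all clause and
variable vertices, since their degrees are odd. It also permutes the connected
subgraphs $B_c$ formed by the six ports and eight clause vertices of a clause
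$c$. If $B_c$ has no fixed vertex, then it lies on one side. If it has a fixed
vertex, then it is mapped to itself and has ports on both sides. Two ports of
different variables in $B_c$ have a moved common neighbour, so they cannot lie on
opposite sides. Hence, in this case, the two ports of one variable lie on
opposite sides and the other four ports are fixed.

Thus the two ports of $x$ in $c$ are both fixed, or on opposite sides, or on the
same side. This state does not depend on $c$. Indeed, if $(c,x,i)$ is fixed, then
$\pi$ exchanges its two variable neighbours, which forces all their common
neighbours to be fixed. If it is moved, then all ports $(c',x,i)$ are moved and
lie on the side of these variable vertices.

If the third state occurs for one variable of a clause, it occurs for all three.
By connectivity, all ports of $G$ would then lie on one side, which is
impossible. So the variables in the second state meet every clause exactly once.
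This proves hardness for $r=2$.

For $r\ge3$, enlarge each edge of $G$ by $r-2$ new vertices of degree one. A
stable involution of $G$ extends to this $r$-graph. Conversely, as $G$ has
minimum degree at least $2$, a stable involution of the $r$-graph preserves
$V(G)$. It maps no edge to itself, so its restriction to $G$ is stable.
\end{proof}

\section{Concluding remarks}

Connectivity is needed in Corollary~\ref{cor:levi}, and it should also be read
into \cite[Theorem~1.2]{Sid}. Take a connected linear $3$-regular $3$-graph that
is not isomorphic to its dual; examples exist on $11$ vertices \cite{BBP}. Its
disjoint union with the dual has no stable involution, since all degrees are odd
and the two components are not isomorphic. So the union is not positive. Its Levi
graph, however, consists of two copies of one graph and is positive.

Theorems~\ref{th:upper} and~\ref{th:lower} leave a wide gap, which we have not
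been able to close. Each additional exponential in $Q(H)$ comes from splitting an
orbit of edges, where the ratio amplified in Lemma~\ref{lem:merge} depends on the
witnesses already constructed.

\begin{problem}
Fix $r$. Does every non-positive $r$-graph with $m$ edges have a witness of size
$2^{m^{O(1)}}$? If not, is there a bound by a tower of fixed height?
\end{problem}

\end{document}
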